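# Automorphic models for diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a 2-connected compact smooth manifold of dimension at least 8 with 2-connected boundary. We model the real homotopy type of $B\mathrm{Diff}_\partial(M)$, in all degrees, by differential forms on an arithmetic locally symmetric space, with algebraic coefficients and a differential invariant under the ambient Lie group. This gives a formula for the characteristic classes of smooth $M$-bundles in terms of automorphic forms, and shows that discrete series cusp forms yield non-zero classes. We also construct Hecke operators on the rational cohomology of $B\mathrm{Diff}_\partial(M)$. The main geometric idea is to rationalize a space of embeddings by shrinking its source.

## 1 Introduction

For a simply connected manifold $M$ of high dimension, the action of diffeomorphisms on homology gives a fiber sequence
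$$B\mathrm{Diff}_\partial(M)_u\longrightarrow B\mathrm{Diff}_\partial(M)\longrightarrow B\Gamma \tag{1}$$
in which $\Gamma$ is an arithmetic subgroup of a reductive group $G$. One would like to know how the cohomology of $\Gamma$ enters that of the total space.

Berglund–Stoll [BS] answered this for block diffeomorphisms. There the analogue of (1) comes rationally from an algebraic action of $G$ on a dg Lie algebra, and its Serre spectral sequence collapses. Pseudo-isotopy theory relates block diffeomorphisms to diffeomorphisms only in a range of degrees. In this paper we treat (1) itself, in all degrees.

Throughout, $M$ is a 2-connected compact smooth manifold of dimension $d\ge 8$ with non-empty 2-connected boundary. We put $G_\infty=\Gamma\cdot G(\mathbb R)^\circ$, write $X=G_\infty/K$ for its symmetric space, and set
$$\Pi=\mathrm{Hom}\bigl(\pi_*B\mathrm{Diff}_\partial(D^d),\mathbb Q\bigr).$$

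**Theorem A** (see Theorem 5.5). *There are a minimal Sullivan algebra $S$ of finite type with an algebraic $G$-action, and a linear map $\tau\colon\Pi\to\Omega^*(X;S)^{G_\infty}$ of degree one with values in the cocycles, such that*
$$\Omega^*\bigl(B\mathrm{Diff}_\partial(M);\mathbb R\bigr)\simeq\bigl(\Omega^*(X;S)^\Gamma\otimes\mathrm{Sym}(\Pi),\ d+\tau\bigr)$$
*as commutative dg algebras. The same $S$ and $\tau$ model the coverings associated to all finite-index subgroups of $\Gamma$.*

Since $\tau$ is invariant under $G_\infty$, and not just under $\Gamma$, the model makes sense with coefficients in any $(\mathfrak g,K)$-module $V$, where $\mathfrak g=\mathrm{Lie}(G_\infty)$. We define
$$\mathcal H_M^*(V)=H^*\bigl(C^*(\mathfrak g,K;V\otimes S)\otimes\mathrm{Sym}(\Pi),\ d+\tau\bigr).$$
Let $m(\pi)$ be the multiplicity of an irreducible representation $\pi$ in the cusp forms on $\Gamma\backslash G_\infty$. The formulas of Matsushima, Borel and Franke then extend to diffeomorphism groups.

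**Corollary B** (see §5.3).

1. *If $\Gamma$ is a congruence subgroup, then $H^*(B\mathrm{Diff}_\partial(M);\mathbb C)\cong\mathcal H^*_M(\mathcal A)$, where $\mathcal A$ is the space of automorphic forms on $\Gamma\backslash G_\infty$.*
2. *In general, $\bigoplus_\pi\mathcal H_M^*(\pi)^{m(\pi)}$ injects into $H^*(B\mathrm{Diff}_\partial(M);\mathbb C)$. This is an isomorphism if $\Gamma$ is cocompact.*
3. *If $G^\circ$ is semisimple and $\pi$ is in the discrete series, then with $q=\frac12\dim X$,*
$$\mathcal H_M^n(\pi)\cong H^q\bigl(\mathfrak g,K;\pi\otimes H^{n-q}(B\mathrm{Diff}_\partial(M)_u;\mathbb C)\bigr).$$
*In particular, the part of $H^q(\Gamma;\mathbb C)$ given by discrete series cusp forms injects into $H^q(B\mathrm{Diff}_\partial(M);\mathbb C)$.*

For example, let $M$ be $\#^g(S^n\times S^n)$ minus a disk, with $n\ge5$ odd. Every non-zero holomorphic Siegel cusp form of genus $g$ and weight $g+1$ for $\Gamma$ gives a non-zero characteristic class of degree $g(g+1)/2$.

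The formula of [BS] is false for diffeomorphisms. For $\#^g(S^n\times S^{n+1})$ minus a disk, the index theorem of Dwyer–Weiss–Williams [DWW] kills the Borel classes of $\Gamma$, see [ER]. These classes are represented by invariant forms. Theorem A shows that invariant forms are the only source of such failures.

**Corollary C** (see §5.3). *Let $f\colon B\to B\Gamma$ be a map from a connected space. Assume that the $G_\infty^\circ$-invariant forms of positive degree on $X$ vanish in the cohomology of the finite covering of $B$ associated to $\Gamma\cap G_\infty^\circ$. Then there is an isomorphism of graded algebras*
$$H^*\bigl(f^*B\mathrm{Diff}_\partial(M);\mathbb Q\bigr)\cong H^*\bigl(B;H^*(B\mathrm{Diff}_\partial(M)_u;\mathbb Q)\bigr).$$

We now describe the objects above more precisely. The group $\Gamma$ is the image of $\pi_0\mathrm{Diff}_\partial(M)$ in the automorphisms of the semisimplification of $H_*(M;\mathbb Q)$, and $G$ is its Zariski closure. The algebra $S$ models a covering of a classifying space of self-embeddings of $M$. The map $\tau$ represents the obstruction to turning a family of self-embeddings into a family of diffeomorphisms.

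Let $\widetilde G$ be the simply connected cover of the derived group of $G^\circ$. Let $\Gamma_{\mathbb Q}\subseteq G(\mathbb Q)$ be generated by $\Gamma$ and the image of $\widetilde G(\mathbb Q)$. Theorem A rests on the fact that this much larger group is a hidden symmetry of (1).

**Theorem D** (see Theorem 5.4). *Up to fiberwise rational equivalence, the fibration (1) is pulled back from a fibration over $B\Gamma_{\mathbb Q}$. In particular, the Hecke algebra of $(\Gamma_{\mathbb Q},\Gamma)$ acts on $H^*(B\mathrm{Diff}_\partial(M);\mathbb Q)$ and on the Serre spectral sequence of (1).*

To prove this we construct codimension zero submanifolds $M=N_0\supset N_1\supset\cdots$ which behave like the sublattices $i!\,\mathbb Z^r\subset\mathbb Z^r$. Every rational symmetry of $M$, in the sense of embedding calculus, is realized by an actual embedding of some $N_i$ into $M$. The complements of these embeddings are rationally acyclic, and their diffeomorphism groups agree with that of a disk up to finite groups. The remaining obstruction lives on a quotient of a product of Bruhat–Tits buildings, and this quotient is rationally acyclic.

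*Remark.* The results are structural: we do not compute $\Pi$, and we give no closed formulas for $S$ or $\tau$. We also require 2-connectivity where [BS] requires simple connectivity, since we need all handles to have codimension at least three.

### Related work

The use of the reductive quotient follows Berglund–Zeman [BZ] and Berglund–Stoll [BS]. Section 3.1 adapts the arithmeticity arguments of Sullivan [Sul] and Wilkerson [Wil] to presheaves.

The comparison of diffeomorphisms with self-embeddings is due to Weiss [Wei21] and Kupers [Kup]. It was used to prove finiteness theorems [Kup, BKK], and by Kupers–Randal-Williams [KR] to prove that the cohomology of the Torelli groups of $\#^g(S^n\times S^n)$ is algebraic. Those results concern the individual cohomology groups, whereas ours concern the fibration (1). Naef–Stoll [NS] take steps towards a model for $B\mathrm{Diff}_\partial(M)$ in the concordance stable range.

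Rationalizations of embedding calculus are studied in [FTW, KK], and Willwacher [Wi] gives graph complex models for them. Invariance of embedding spaces under homology equivalences of the source appears in other forms in [ALV, GR]. The removal of $\pi_2$ in Lemma 5.1 is modeled on the 2-type invariance of Krannich–Kupers [KK]. The passage from $\Gamma_{\mathbb Q}$ to invariant forms uses theorems of Borel–Yang [BY] and Franke [Fra].

## 2 Preliminaries

This section collects what we need about arithmetic groups, embedding calculus and cobordisms.

### 2.1 Conventions

Categories are $\infty$-categories, and fibers and colimits are homotopical. We write $|\mathcal C|$ for the classifying space and $h\mathcal C$ for the homotopy category of $\mathcal C$. A *rational equivalence* is a map inducing an isomorphism on rational homology. Algebraic groups are linear and defined over $\mathbb Q$.

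A space has *finite homotopy* if its set of components and all of its homotopy groups are finite. The components of such a space are rationally acyclic. A map of connected spaces is an *isogeny* if its fiber has finite homotopy. If $g$ and $g\circ f$ are isogenies, then so is $f$.

### 2.2 Arithmetic groups

We use the standard properties of arithmetic groups, and strong approximation, as found in [PR].

**Lemma 2.1.** *Let $\phi\colon H\to H'$ be a surjection of algebraic groups with unipotent kernel $U$. Let $\Lambda\subset H(\mathbb Q)$ be a finitely generated subgroup such that $\phi(\Lambda)$ is arithmetic and $\Lambda\cap U$ is Zariski dense in $U$. Then $\Lambda$ is arithmetic.*

*Proof.* Filter a faithful representation of $H$ so that $U$ acts trivially on the quotients. These quotients contain $\Lambda$-invariant lattices. Split the filtration linearly and rescale the lattices successively. This gives a lattice preserved by a finite symmetric generating set of $\Lambda$, so $\Lambda$ lies in an arithmetic group $\Lambda'$. The index is finite because $\Lambda\cap U$ has finite index in $\Lambda'\cap U$, and $\phi(\Lambda)$ has finite index in $\phi(\Lambda')$. ∎

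**Notation 2.2.** Let $H$ be an algebraic group with unipotent radical $U$ and a Zariski dense arithmetic subgroup $\Lambda$. Let $\Gamma$ be the image of $\Lambda$ in $G=H/U$. Define $\widetilde G$, $\Gamma_{\mathbb Q}$, $G_\infty$ and $X$ as in the introduction, and let $\Lambda_{\mathbb Q}\subseteq H(\mathbb Q)$ be the preimage of $\Gamma_{\mathbb Q}$.

By Zariski density, no $\mathbb Q$-simple factor of $\widetilde G$ is compact over $\mathbb R$. Hence $\widetilde G(\mathbb Q)$ is dense in $\widetilde G(\mathbb A_f)$.

**Lemma 2.3.** *Let $\Lambda_{\mathbb Q}$ act on a rationally acyclic simplicial set $J$, with all stabilizers commensurable with $\Lambda$. Then $J/\Lambda_{\mathbb Q}$ is rationally acyclic.*

*Proof.* We use the following consequence of averaging. If a group acts on a rationally acyclic simplicial set and is a directed union of subgroups with finite orbits, then the quotient is rationally acyclic.

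Let $Y$ be the barycentric subdivision of the restricted product, over all primes $p$, of the Bruhat–Tits buildings of $\widetilde G(\mathbb Q_p)$. The restriction is with respect to the vertices fixed by $\widetilde G(\mathbb Z_p)$ for almost all $p$. The complex $Y$ is contractible, and $G(\mathbb Q)$ acts on it through its action on $\widetilde G$. Arithmetic subgroups have finite orbits on $Y$.

By strong approximation, $Y/\widetilde G(\mathbb Q)$ is a restricted product of chambers, so it is contractible. Its quotient $Y/\Lambda_{\mathbb Q}$ by $\Gamma$ is therefore rationally acyclic.

Let $\Delta\subset\Gamma_{\mathbb Q}$ be the stabilizer of a simplex of $Y$. It contains a finite-index subgroup of $\Gamma$, and its preimage in $\widetilde G(\mathbb Q)$ is arithmetic. Since $\Gamma$ surjects onto the cokernel of $\widetilde G(\mathbb Q)\to\Gamma_{\mathbb Q}$, the group $\Delta$ is commensurable with $\Gamma$. By Lemma 2.1, its preimage in $\Lambda_{\mathbb Q}$ is a directed union of arithmetic groups. Each of these has finite orbits on $J$.

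Now consider the projections
$$J/\Lambda_{\mathbb Q}\longleftarrow(J\times Y)/\Lambda_{\mathbb Q}\longrightarrow Y/\Lambda_{\mathbb Q}.$$
Over a simplex, the fiber is the quotient of $Y$, respectively $J$, by a stabilizer. All these quotients are rationally acyclic, so both maps are rational equivalences. ∎

### 2.3 Classes that extend to the rational points

The theorem of Borel–Yang [BY, Theorem 2.1] states the following. For a connected, simply connected, absolutely almost simple group $\mathbf G$ over a number field $k$, restriction gives an isomorphism
$$H^*_{\mathrm{ct}}(\mathbf G(k\otimes\mathbb R);\mathbb R)\cong H^*(\mathbf G(k);\mathbb R).$$
By the van Est and Künneth theorems, $H^*(\widetilde G(\mathbb Q);\mathbb R)$ is thus the algebra of invariant forms on the symmetric space of $\widetilde G$. We need a complement for non-trivial coefficients.

**Lemma 2.4.** *Let $V$ be a non-trivial irreducible complex representation of $\widetilde G$, and let $\Gamma_1$ be an arithmetic subgroup. Then $H^*(\widetilde G(\mathbb Q);V)\to H^*(\Gamma_1;V)$ is zero.*

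*Proof.* By transfer we may assume that $\Gamma_1$ is a congruence subgroup. A non-zero class in the image has the Hecke eigenvalues of the trivial representation. Franke's theorem [Fra, Theorem 18] computes $H^*(\Gamma_1;V)$, Hecke-equivariantly, by automorphic forms with the generalized infinitesimal character of $V^\vee$. So there is an automorphic representation $\pi$ with this infinitesimal character such that $\pi_p$ is trivial for almost all $p$.

By [Lan], $\pi$ is a constituent of the normalized induction of $\sigma\otimes|\lambda|$ from a parabolic subgroup. Here $\sigma$ is a unitary cuspidal representation of a Levi subgroup $L$, and $\lambda$ is a real combination of rational characters of $L$. Fix a maximal torus $T\subset L$ and a Galois number field $k$ splitting it. Let $\rho$ and $\rho_L$ be the half-sums of positive roots of $\widetilde G$ and $L$.

For almost all $p$ that split completely in $k$, the Satake parameter of $\sigma_p\otimes|\lambda|$ is given by a Weyl conjugate $\mu$ of $\rho$. We take $\mu$ to be $L$-dominant. Since $\mu$ is regular and integral, $\nu=\mu-\lambda-\rho_L$ is $L$-dominant. The spherical function of $\sigma_p$ is bounded, so $\rho_L+\nu$ lies in the convex hull of the orbit of $\rho_L$ under the Weyl group of $L$ [Mac, Theorem 4.7.1]. Comparing norms gives $\nu=0$. Thus $\sigma_p$ is trivial, and $\lambda+\rho_L$ is conjugate to $\rho$.

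The forms in $\sigma$ are therefore invariant under the closed subgroup of $L(\mathbb A)$ generated by $L(\mathbb Q)$ and these groups $L(\mathbb Q_p)$. This subgroup contains $L^{\mathrm{der}}(\mathbb A)$, by strong approximation for the simply connected group $L^{\mathrm{der}}$. It also contains the norms from $T(\mathbb A_k)$, because a Hecke character of $k$ that is trivial at almost all primes of degree one is trivial. Hence it contains $L(\mathbb R)^\circ$.

It follows that $\sigma$ has infinitesimal character $\rho_L$. So $\pi$ has infinitesimal character $\lambda+\rho_L$, which is conjugate to $\rho$. This forces $V$ to be trivial, a contradiction. ∎

**Proposition 2.5.** *Let $V$ be a finite-dimensional algebraic representation of $G$. Every class in the image of $H^*(\Gamma_{\mathbb Q};V)\to H^*(\Gamma;V)$ is represented by a $G_\infty$-invariant form on $X$ with values in $V^{G^\circ}\otimes\mathbb R$.*

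*Proof.* Let $T$ be the connected center of $G^\circ$. Choose torsion-free arithmetic subgroups $\Gamma_T\subset T(\mathbb R)^\circ$ and $\Gamma_1\subset\widetilde G(\mathbb Q)$ that map to $\Gamma$. The image of their product has finite index in $\Gamma$. The restriction of our class to $\Gamma_T\times\Gamma_1$ extends to $\Gamma_T\times\widetilde G(\mathbb Q)$.

Decompose $V\otimes\mathbb C$ into irreducibles $\chi\boxtimes V_1$. The abelian group $\Gamma_T$ is Zariski dense in $T$, so $H^*(\Gamma_T;\chi)=0$ for $\chi\ne1$. Density also implies that $\Gamma_T$ is cocompact in $T(\mathbb R)$, so $H^*(\Gamma_T;\mathbb R)$ consists of invariant forms.

By the Künneth theorem, Lemma 2.4 and Borel–Yang, the restricted class is represented by a $G_\infty^\circ$-invariant form with values in $V^{G^\circ}\otimes\mathbb R$. Average this form over the finite group $G_\infty/G_\infty^\circ$. The class does not change, since that group is a quotient of $\Gamma$ and restriction to finite-index subgroups is injective. ∎

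### 2.4 Embedding calculus

Fix a simply connected spin $(d-1)$-manifold $Z$, which is closed or the interior of a compact manifold, and put $C=Z\times[0,1)$. A *$Z$-manifold* is a simply connected spin $d$-manifold obtained from a collar on $Z$ by attaching finitely many handles. We discard the part of its boundary outside $Z$. We call it *thin* if the handles can be chosen of index at most $d-3$. Embeddings are the identity near $Z$. This subsection and Theorem 4.3 will also be applied in dimension $d-1$.

Let $\mathrm{Disc}$ be the category of the manifolds $C\sqcup\coprod_j\mathbb R^d$, with embeddings equipped with a lift to spin frame bundles relative to $Z$. Let $\mathrm{Disc}_k$ be its full subcategory on the objects with $j\le k$. A spin manifold $N$ with boundary $Z$ defines a presheaf $E_N$ on $\mathrm{Disc}$. Its value $E_N(j)$ is the space of $j$ distinct ordered points of $N$, each with a spin frame.

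If $N$ is a $Z$-manifold, these values are simply connected with finitely generated homotopy groups, and $E_N(0)\simeq *$. The presheaf $E_C$ is representable, so $\mathrm{Map}(E_C,E_N)\simeq *$. An embedding of $Z$-manifolds has a unique spin lift. We write $\mathrm{Map}_k$ for maps of presheaves on $\mathrm{Disc}_k$.

**Proposition 2.6** (Goodwillie–Klein–Weiss). *If $N$ and $N'$ are $Z$-manifolds and $N$ is thin, then $\mathrm{Emb}(N,N')\to\mathrm{Map}_k(E_N,E_{N'})$ is at least $(k-d)$-connected.*

*Proof.* Without spin structures this is the convergence theorem [GW, GK], in the presheaf formulation of [BdBW, §9]. The functor of spin embeddings is the pullback of the functor of embeddings along the map from spin bundle maps to bundle maps. These last two functors have degree at most one, and Taylor approximation preserves pullbacks. So the spin comparison map is a pullback of the usual one. ∎

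A presheaf is *finite* if it is obtained from representables by finitely many finite colimits. For a presheaf $A$ of abelian groups we put $H^n(F;A)=\pi_0\mathrm{Map}(F,K(A,n))$. The next proof is the handle induction of [Wei99].

**Lemma 2.7.** *For a $Z$-manifold $N$, the restriction of $E_N$ to $\mathrm{Disc}_k$ is finite. Moreover $H^n(E_N;A)=0$ for all $A$ and all $n>k(d+1)$.*

*Proof.* We allow arbitrary finite handlebodies and induct on the top handle index $q$.

If $q>0$, choose disjoint closed sets $L_0,\dots,L_k$, each consisting of one cocore in every $q$-handle. A configuration of at most $k$ points misses some $L_t$. So $E_N$ is the colimit of the presheaves of the manifolds $N\setminus\bigcup_{t\in I}L_t$, over the non-empty subsets $I\subseteq\{0,\dots,k\}$. These manifolds have smaller top handle index.

If $q=0$, then $E_N$ is the colimit of the representables given by the sets of at most $k$ of the $0$-handles.

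In both cases the indexing poset is finite of dimension at most $k$, and there are at most $d+1$ steps. ∎

Let $\Phi_j(N)$ be the fiber of $E_N(j+1)\to E_N(j)$ over a configuration in $C$. It is the spin frame bundle of $N$ minus $j$ points. By excision, forgetting these points gives an isomorphism
$$H_*(\Phi_j(N),\Phi_j(C))\cong H_*(\Phi_0(N),\Phi_0(C)). \tag{2}$$
Also $N\simeq E_N(1)_{h\mathrm{Spin}(d)}$. By induction on $j$, it follows that an embedding of $Z$-manifolds is a rational equivalence if and only if the induced map of presheaves is a pointwise rational equivalence.

### 2.5 Cobordisms and the Weiss fiber sequence

Let $\mathrm{Cob}$ be the category of compact $(d-1)$-manifolds with boundary identified with $S^{d-2}$, and cobordisms that are products along the boundary. Its mapping spaces have the form $\coprod_WB\mathrm{Diff}_\partial(W)$. Boundary connected sum makes it $E_{d-1}$-monoidal with unit $D^{d-1}$.

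The identity component of the endomorphisms of the unit is $\mathcal D=B\mathrm{Diff}_\partial(D^d)$. Thus $\mathcal D$ is a $d$-fold loop space, and $B\mathcal D$ is a monoidal subgroupoid of $\mathrm{Cob}$. For $d\ge8$ the homotopy groups of $\mathcal D$ are finitely generated [Kup, Theorem A]. Therefore $H^*(B\mathcal D;\mathbb Q)$ is free on a copy of $\Pi$ shifted up by one. We choose the generators to be suspensions of classes of $B^2\mathcal D$, and call them the *standard generators*.

Regard $M$ as a cobordism from $\bar Z=\partial M\setminus\mathrm{int}\,D^{d-1}$ to $D^{d-1}$, and let $Z$ be the interior of $\bar Z$. The inclusions of both ends are 2-connected. So $M$ has a handle decomposition with indices in $[3,d-3]$, see [Wal]. In particular it is a thin $Z$-manifold.

By isotopy extension, the undercategory $\mathrm{Cob}_{\bar Z/}$ is the category of cobordisms $N$ starting at $\bar Z$ and their embeddings. The projection to $\mathrm{Cob}$ sends $N$ to its outgoing boundary $\partial_+N$, and an embedding to its complement. Let $\mathcal B$ be the component of $M$ in the preimage of $B\mathcal D$. We obtain the Weiss fiber sequence [Kup, §4]
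$$B\mathrm{Diff}_\partial(M)\longrightarrow\mathcal B\xrightarrow{\ w\ }B\mathcal D. \tag{3}$$

An invertible endomorphism of $D^{d-1}$ is a homotopy disk with parametrized boundary, and there are finitely many of these. Hence $\mathcal B$ is a finite covering of $B\mathrm{Emb}(M,M)^\times$, where $\times$ denotes the invertible components.

## 3 Algebraicity of self-embeddings

In this section we prove the analogue of the Berglund–Stoll theorem for the space $\mathcal B$.

### 3.1 Automorphisms of finite presheaves

Let $F$ be a presheaf whose values are simply connected with finitely generated homotopy groups. For a commutative $\mathbb Q$-algebra $R$, put $F_R(c)=\mathrm{Map}_{\mathrm{cdga}}(\Omega^*F(c),R)$. Then $\pi_nF_R=\pi_nF\otimes R$, and $F_{\mathbb Q}$ is the pointwise rationalization of $F$.

The space $\mathrm{Map}(F,F_R)$ is the opposite of the endomorphism monoid of the diagram of $R$-cdgas $\Omega^*(F)\otimes R$. We write $\mathrm{aut}_R(F)$ for its invertible components. We also put $F_{\mathbb Z}=F$ and $\mathrm{aut}_{\mathbb Z}(F)=\mathrm{aut}(F)$.

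**Proposition 3.1.** *Suppose that $F$ is finite, and that the indexing category has finitely many objects and mapping spaces with degreewise finitely generated homology.*

1. *The functor $R\mapsto\pi_0\mathrm{aut}_R(F)$ is an algebraic group $\mathcal E(F)$. The map $\pi_0\mathrm{aut}(F)\to\mathcal E(F)(\mathbb Q)$ has finite kernel and arithmetic image.*
2. *For $i\ge1$, the group $\pi_i\mathrm{aut}(F)$ is finitely generated, and $\pi_i\mathrm{aut}_R(F)\cong\pi_i\mathrm{aut}(F)\otimes R$ naturally in $R$.*
3. *A closed subgroup of $\mathcal E(F)$ that acts unipotently on every $\pi_nF(c)\otimes\mathbb Q$ is unipotent.*

*Proof.* Let $F_n$ be the pointwise $n$-truncation of $F$. Since $F$ is finite, the map of monoids
$$\mathrm{Map}(F,F_R)\longrightarrow\mathrm{Map}(F,(F_n)_R)\simeq\mathrm{Map}(F_n,(F_n)_R)$$
has connectivity tending to infinity with $n$, uniformly in $R$. So it suffices to prove the statements for each $F_n$. We do this by induction, starting from $F_1=*$.

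Put $A=\pi_nF$. By the assumption on the category, the chains of $F_{n-1}$ can be built from finitely many representable cells in each degree. Thus $H^*(F_{n-1};A)$ is degreewise finitely generated and commutes with $-\otimes R$. Let $\kappa\in H^{n+1}(F_{n-1};A)$ be the Postnikov invariant.

An endomorphism of $F_n$ over $R$ consists of an endomorphism $f$ of $F_{n-1}$ over $R$, an endomorphism $a$ of $A\otimes R$, and a homotopy $f^*\kappa\simeq a_*\kappa$. It is invertible exactly when $f$ and $a$ are. This gives a fiber sequence, valid also for $R=\mathbb Z$,
$$\mathrm{aut}_R(F_n)\to\mathrm{aut}_R(F_{n-1})\times\mathrm{Aut}_R(A\otimes R)\to\mathrm{Map}(F_{n-1},K(A\otimes R,n+1)),$$
whose second map is the action on $\kappa$. Its long exact sequence ends in
$$\pi_1\mathrm{aut}_R(F_{n-1})\to H^n(F_{n-1};A)\otimes R\to\pi_0\mathrm{aut}_R(F_n)\to\mathrm{Stab}_R(\kappa)\to1.$$

A group-valued functor which is, for every $R$, an extension of two algebraic groups is itself algebraic. Indeed, the Yoneda lemma provides a section, so the underlying functor is a product of affine schemes. In characteristic zero, homomorphisms of vector groups are linear, and commutative extensions of vector groups are vector groups. The long exact sequence now gives (2). It also shows that $\mathcal E(F_n)$ is an extension, by a vector group, of the closed subgroup $\mathrm{Stab}(\kappa)$ of $\mathcal E(F_{n-1})\times\mathrm{Aut}(A\otimes\mathbb Q)$. This proves algebraicity and (3).

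The ring $\mathrm{End}(A)$ maps with finite kernel onto an order in $\mathrm{End}(A\otimes\mathbb Q)$. So $\mathrm{Aut}(A)$ maps with finite kernel onto an arithmetic group. The torsion of $H^{n+1}(F_{n-1};A)$ is finite, so the stabilizer of $\kappa$ has finite index in the integral stabilizer of $\kappa\otimes 1$. By induction, $\mathrm{Stab}_{\mathbb Z}(\kappa)\to\mathrm{Stab}_{\mathbb Q}(\kappa)$ has finite kernel and arithmetic image. Finally, the kernel of $\pi_0\mathrm{aut}(F_n)\to\mathrm{Stab}_{\mathbb Z}(\kappa)$ maps with finite kernel onto a lattice in the vector group. Lemma 2.1 completes the proof of (1). ∎

### 3.2 Self-embeddings

**Proposition 3.2.** *Let $N$ be a thin $Z$-manifold. Parts (1) and (2) of Proposition 3.1 hold for the presheaf $E_N$ on all of $\mathrm{Disc}$, and $\mathrm{aut}(E_N)\simeq\mathrm{Emb}(N,N)^\times$. The action of $\mathcal E(E_N)$ on $H_*(N;\mathbb Q)$ has unipotent kernel.*

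*Proof.* By Lemma 2.7, Proposition 3.1 applies to the restriction of $E_N$ to $\mathrm{Disc}_k$. Let $\mathcal E_k$ be the resulting group. For $k\ge1$ it acts on the homology of $N\simeq E_N(1)_{h\mathrm{Spin}(d)}$.

Let $u\in\mathcal E_k(\mathbb C)$ act trivially on this homology. We argue in the language of spaces, with all constructions performed on cdgas over $\mathbb C$. The automorphism $u$ commutes with $N\to B\mathrm{Spin}(d)$, so it acts unipotently on the homology of the fiber $\Phi_0(N)$. It also commutes with the map from $E_C$, so it acts on the pairs $(\Phi_j(N),\Phi_j(C))$, trivially on the subspace.

By (2), $u$ acts unipotently on the homology of $\Phi_j(N)$ for $j<k$, and hence on its homotopy groups. By induction it acts unipotently on the homotopy groups of $E_N(j)$ for $j\le k$. So the kernel of $\mathcal E_k\to\mathrm{GL}(H_*(N;\mathbb Q))$ is unipotent, by Proposition 3.1(3).

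In particular the kernel of $\mathcal E_{k+1}\to\mathcal E_k$ is unipotent. For large $k$, Proposition 2.6 shows that it has a finite arithmetic subgroup, so it is trivial. The $\mathcal E_k$ then form a descending chain of closed subgroups, which stabilizes. The higher homotopy groups stabilize by Propositions 2.6 and 3.1(2). The claims follow by passing to the limit over $k$. ∎

### 3.3 An equivariant model

Put $\mathcal E=\mathcal E(E_M)$ and $\mathcal R=B\mathrm{aut}_{\mathbb Q}(E_M)$. For a subgroup $\Delta\subseteq\mathcal E(\mathbb Q)$, let $\mathcal R_\Delta$ be the associated covering of $\mathcal R$.

Let $\Lambda\subset\mathcal E(\mathbb Q)$ be the image of $\pi_0\mathrm{Diff}_\partial(M)$. By (3) it is also the image of $\pi_1\mathcal B$, so it is arithmetic. Let $H$ be its Zariski closure, and adopt Notation 2.2. By the last statement of Proposition 3.2, the groups $G$ and $\Gamma$ are those of the introduction.

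**Proposition 3.3.** *There is a minimal Sullivan algebra $S$ of finite type with an algebraic $G$-action such that $\mathcal R_{H(\mathbb Q)}\simeq\langle S\rangle_{hG(\mathbb Q)}$ over $BG(\mathbb Q)$, where $\langle S\rangle$ is the realization of $S$. The induced map $\mathcal B\to\langle S\rangle_{h\Gamma}$ is a rational equivalence on fibers over $B\Gamma$.*

*Proof.* We work with functors from commutative $\mathbb Q$-algebras to spaces. Let $\mathbf B(R)$ be the covering of $B\mathrm{aut}_R(E_M)$ associated to $H(R)$. Its higher homotopy groups are algebraic representations of $H$. The group $U$ acts unipotently on them and on itself. So the Postnikov tower of $\mathbf B\to BG$ can be refined to a tower in which each stage is classified by a class in $H^{n+1}(\mathbf B';V\otimes\mathcal O)$. Here $\mathbf B'$ is the previous stage, $V$ is a finite-dimensional $G$-representation, and $\mathcal O(R)=R$. Each $n\ge1$ occurs finitely often.

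For a Sullivan algebra $S'$, let $\mathrm{Spec}\,S'$ be the functor $R\mapsto\mathrm{Map}(S',R)$. Toën's theorem on affine stacks [Toë, §2.2] gives $H^*(\mathrm{Spec}\,R\times\mathrm{Spec}\,S';\mathcal O)=R\otimes H^*(S')$.

Suppose inductively that $\mathbf B'=(\mathrm{Spec}\,S')_{hG}$. The bar construction gives a spectral sequence from the algebraic group cohomology $H^*(G;H^*(S')\otimes V)$ to $H^*(\mathbf B';V\otimes\mathcal O)$. Since $G$ is reductive, we obtain
$$H^{n+1}(\mathbf B';V\otimes\mathcal O)=H^{n+1}\bigl((S'\otimes V)^G\bigr).$$
The classifying class is thus represented by an equivariant map from $V^\vee$ to the cocycles of $S'$. The corresponding Hirsch extension models the next stage. Let $S$ be the union of these extensions. It is minimal because its generators are dual to the homotopy groups of its realization. Evaluating at $\mathbb Q$ proves the first claim.

By Proposition 3.2, the map on fibers over $B\Gamma$ is a rational equivalence on universal covers. On fundamental groups it has finite kernel, and its image is an arithmetic subgroup of $U(\mathbb Q)$. Such a homomorphism induces an isomorphism on homology with unipotent rational coefficients. The second claim follows by comparing Serre spectral sequences. ∎

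## 4 Rationalization by shrinking

In this section we realize the rational mapping spaces of Section 3 by actual embeddings.

### 4.1 Isogenies and divisible towers

**Lemma 4.1.** *Let $N\subset N'$ be compact spin $d$-manifolds such that $N$, $N'$ and their boundaries are simply connected. If the inclusion is 2-connected and a rational equivalence, then $B\mathrm{Diff}_\partial(N)\to B\mathrm{Diff}_\partial(N')$ is an isogeny.*

*Proof.* We may assume that $N$ lies in the interior of $N'$. Put $W=N'\setminus\mathrm{int}\,N$, and take $Z=\partial N'$ in this proof. The manifold $W$ is simply connected and $(W,\partial N)$ is 2-connected, so $W$ is a thin $Z$-manifold. By Poincaré duality, $Z\to W$ is a rational equivalence. By isotopy extension, the fiber in question is a union of components of $\mathrm{Emb}(W,N')$.

Restrict to $\mathrm{Disc}_k$ and let $A=\pi_nE_{N'}$. Since $A(0)=0$, we have $H^*(E_W;A)=H^*(E_W,E_C;A)$. These groups are finitely generated and rationally trivial, hence finite. They vanish above a degree independent of $A$. The Postnikov tower of $E_{N'}$ now shows that $\mathrm{Map}_k(E_W,E_{N'})$ has finite homotopy. Apply Proposition 2.6. ∎

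**Definition 4.2.** A *divisible tower* is a sequence $N_0\supset N_1\supset\cdots$ of thin $Z$-manifolds such that the inclusions are rational equivalences and $\mathrm{colim}_iH^*(N_i,Z;\mathbb F_p)=0$ for every prime $p$.

For a divisible tower, the maps $E_{N_i}\to E_{N_0}$ become equivalences after rationalization. This defines the map in the next theorem.

**Theorem 4.3.** *For a divisible tower and any $Z$-manifold $N'$, the map*
$$\mathrm{colim}_i\,\mathrm{Emb}(N_i,N')\longrightarrow\mathrm{Map}\bigl((E_{N_0})_{\mathbb Q},(E_{N'})_{\mathbb Q}\bigr)$$
*is an equivalence. In particular, the left-hand side sends rational equivalences in the variable $N'$ to equivalences.*

*Proof.* First restrict to $\mathrm{Disc}_k$, and fix a prime $p$. Take the colimit over $i$ of the Serre spectral sequences of $\Phi_0(N_i)\to N_i$ and of $E_{N_i}(j+1)\to E_{N_i}(j)$. Using (2) and induction on $j$, we get
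$$\mathrm{colim}_i\,H^*(E_{N_i}(j),E_C(j);\mathbb F_p)=0.$$
These groups are finite-dimensional, and there are finitely many $j$. So for each $t$, the inverse system of presheaves $H_t(E_{N_i},E_C;\mathbb F_p)$ is pro-zero.

Let $A$ be a presheaf of abelian groups with $A(0)=0$. There is a spectral sequence starting at
$$\mathrm{Ext}^s\bigl(H_t(E_{N_i},E_C;\mathbb F_p),A\bigr),$$
with Ext formed in presheaves of chain complexes. It converges to the cohomology of the fiber of multiplication by $p$ on $C^*(E_{N_i};A)$, and it vanishes in the colimit over $i$. Hence $\mathrm{colim}_iH^*(E_{N_i};A)$ is uniquely divisible. Since each $E_{N_i}$ is finite, this colimit equals
$$\mathrm{colim}_iH^*(E_{N_i};A\otimes\mathbb Q)=H^*(E_{N_0};A\otimes\mathbb Q).$$

Thus the map
$$\mathrm{colim}_i\,\mathrm{Map}_k(E_{N_i},F)\longrightarrow\mathrm{Map}_k(E_{N_0},F_{\mathbb Q})$$
is an equivalence for $F=K(A,n)$. Filtered colimits preserve pullbacks, so it is an equivalence for every Postnikov stage of $E_{N'}$. The bound in Lemma 2.7 is independent of $i$, so it is an equivalence for $F=E_{N'}$.

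By Proposition 2.6, the map from $\mathrm{colim}_i\mathrm{Emb}(N_i,N')$ to $\mathrm{Map}_k(E_{N_0},(E_{N'})_{\mathbb Q})$ is therefore $(k-d)$-connected for every $k$. Pass to the limit over $k$. ∎

### 4.2 Moving through a rational $h$-cobordism

To construct divisible towers we will replace handles by multiples of themselves. The following lemma allows us to reattach the higher handles afterwards.

**Lemma 4.4.** *Let $W\colon P_-\to P_+$ be a spin morphism of $\mathrm{Cob}$ with $W$ and $P_\pm$ simply connected. Assume that both inclusions $P_\pm\to W$ are 2-connected rational equivalences. Let $T_0\supset T_1\supset\cdots$ be a divisible tower of codimension zero submanifolds of $P_+$, relative to an open disk in $\partial P_+$. Then, for large $i$, the inclusion of $T_i$ extends to an embedding of cobordisms $T_i\times[0,1]\to W$.*

*Proof.* Build $W$ on $P_+$ with handles of index in $[3,d-3]$. Split each group of the handle complex into its cycles and a complement, and realize adapted bases by handle slides. In each index, attach the handles of the complement first.

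The handle complex is rationally acyclic. So $W$ becomes a composite of cobordisms, each having $r$ handles of index $j$ and $r$ handles of index $j+1$, with $3\le j\le d-4$ and a boundary matrix of non-zero determinant. All intermediate levels are simply connected. Since a tail of a divisible tower is divisible, we may assume that $W$ is one such cobordism.

We construct a rationally acyclic submanifold $Q\subset P_+$ over which all handles are attached. Join the attaching regions of the $j$-handles by thickened arcs to a half-disk at $\partial P_+$, away from the disk used for the $T_i$. Call the result $Q_1$, and let $P_1$ be the closure of its complement. By general position, $P_1$ is simply connected and its frontier is connected.

Make the attaching spheres of the $(j+1)$-handles transverse to the belt spheres of the $j$-handles. Each attaching sphere then meets $P_1$ in a $j$-sphere with finitely many open disks removed. At least one disk is removed, since the boundary matrix is non-singular. In each sphere, choose disjoint arcs that join the removed disks in the pattern of a tree.

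Each arc, together with an arc in the frontier, bounds a 2-disk in $P_1$. Since $j+2<d-1$, we can take these 2-disks to be embedded and pairwise disjoint, and to meet the attaching spheres only in the given arcs. Add thin neighborhoods of them to $Q_1$. This changes $Q_1$ only by an isotopy, and now each attaching sphere meets the complement of $Q_1$ in a single $j$-disk. Let $Q$ be the union of $Q_1$ with tubular neighborhoods of these disks.

The manifold $Q$ is a half-disk with $r$ handles of index $j-1$ and $r$ handles of index $j$. Up to sign, its boundary matrix is that of $W$, so $Q$ is rationally acyclic. Let $P'$ be the closure of $P_+\setminus Q$. It is simply connected because $j\le(d-1)-3$. By excision and duality,
$$H_*(P_+,P';\mathbb Q)\cong H^{d-1-*}(Q,Q\cap\partial P_+;\mathbb Q)=0.$$
No handle is attached over $P'$, so $W$ contains $P'\times[0,1]$.

Apply Theorem 4.3, in dimension $d-1$, to the rational equivalence $P'\subset P_+$. It shows that $T_i$ can be isotoped into $P'$ for large $i$. The trace of this isotopy, followed by the product over $P'$, is the required embedding. ∎

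### 4.3 Existence of divisible towers

**Theorem 4.5.** *There is a divisible tower $M=N_0\supset N_1\supset\cdots$ in which each $N_i$ is a cobordism starting at $\bar Z$ with handles of index in $[3,d-3]$.*

*Proof.* Let $N$ be such a cobordism, with skeleta $N^{(j)}$, and let $m\ge1$. We construct $N'\subset N$ with one handle for each handle of $N$. The inclusion will preserve skeleta, and on handle complexes it will be diagonal with entries that are non-zero multiples of $m$. It is then a rational equivalence, and it is zero on $H^*(-,Z;\mathbb F_p)$ for every $p$ dividing $m$. Repeating the construction with $m=2,3,4,\dots$ proves the theorem.

We first describe multiples of a handle $h=D^j\times D^{d-j}$. Take $a$ parallel copies of its core, and join them, respecting orientations, by boundary connected sums along arcs in the attaching region. A tubular neighborhood of the resulting disk is a handle $h'\subset h$. Its attaching region lies in that of $h$, and the inclusion has degree $a$.

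Start with a smaller collar $N'^{(2)}\subset N^{(2)}$. Suppose that $N'^{(j-1)}\subset N^{(j-1)}$ has been constructed, for some $3\le j\le d-3$, and let $W\colon P_-\to P_+$ be its complement. All handles have codimension at least three, so $W$ and $P_\pm$ are simply connected. The homology $H_*(W,P_-)$ is that of the cokernel of the map of handle complexes. It is therefore finite and concentrated in degrees $3,\dots,d-4$. By duality, the same holds for $H_*(W,P_+)$. Thus Lemma 4.4 applies to $W$.

Take iterated multiples of all $j$-handles of $N$, with $a=m,2m,3m,\dots$. Join their attaching regions by thickened arcs to a half-disk at $\partial P_+$, working at each stage inside the previous stage. This gives a sequence $T_0\supset T_1\supset\cdots$ in $P_+$. Each $T_i$ is a thickened wedge of $(j-1)$-spheres with $2\le j-1\le d-4$, and each inclusion multiplies reduced homology by the corresponding $a$. So the sequence is a divisible tower.

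By Lemma 4.4, for some $i\ge1$ the attaching regions in $T_i$ extend to disjoint cylinders through $W$. Attach the handles of the $i$-th stage, prolonged by these cylinders, to $N'^{(j-1)}$. The result is the required $N'^{(j)}$. ∎

## 5 Automorphic models

In this section we extend the map $w$ of (3) over the group $\Gamma_{\mathbb Q}$, and deduce the results of the introduction.

### 5.1 The category of rationally acyclic cobordisms

Let $\mathcal W\subset\mathrm{Cob}$ be the following subcategory. Its objects are the simply connected, rationally acyclic spin manifolds. Its morphisms are the rationally acyclic spin cobordisms $W\colon P\to P'$ for which $P\to W$ is 2-connected.

The category $\mathcal W$ contains $B\mathcal D$, which acts on it through the monoidal structure. Let $\overline{\mathcal W}$ be the homotopy quotient. It has mapping spaces $\mathcal W(P,P')_{h\mathcal D}$ and homotopy category $h\mathcal W$. There is a principal fibration
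$$B\mathcal D\longrightarrow|\mathcal W|\longrightarrow|\overline{\mathcal W}|. \tag{4}$$

**Lemma 5.1.** *The map $|\overline{\mathcal W}|\to|h\mathcal W|$ is a rational equivalence. Consequently, for a standard generator $x\in H^n(B\mathcal D;\mathbb Q)$, the coboundary $\delta x\in H^{n+1}(|\mathcal W|,B\mathcal D;\mathbb Q)$ is pulled back from $H^{n+1}(|h\mathcal W|,*;\mathbb Q)$.*

*Proof.* Let $W\colon P\to P'$ be a morphism of $\mathcal W$. Represent generators of $\pi_2P$ by disjoint embedded spheres. They have trivial normal bundles, since $P$ is spin. Attaching 3-handles along them gives a 2-connected manifold $W_1\supset W$, whose reduced rational homology lies in degree three.

The boundary of $W_1$ is simply connected, and $H_i(W_1,\partial W_1;\mathbb Q)=0$ for $i\le4$. So a basis of $H_3(W_1;\mathbb Q)$ is represented by disjoint embedded 3-spheres in $\partial W_1$. Their normal bundles are trivial. Attaching 4-handles along them gives a 2-connected, rationally acyclic manifold $W_2$ with simply connected boundary.

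Lemma 4.1 applies to both $D^d\subset W_2$ and $W\subset W_2$. Hence the orbit map $\mathcal D\to B\mathrm{Diff}_\partial(W)$ is an isogeny, and $B\mathrm{Diff}_\partial(W)_{h\mathcal D}$ has finite homotopy. Thus all components of mapping spaces of $\overline{\mathcal W}$ are rationally acyclic. Comparing nerves degreewise proves the first claim.

The second claim follows because $x$ is the suspension of a class of $B^2\mathcal D$, and is therefore transgressive in (4). ∎

### 5.2 Extension over the rational points

Fix a tower as in Theorem 4.5. Let $\mathcal M\subset\mathrm{Cob}_{\bar Z/}$ be the category whose objects are the $N_i$ and whose morphisms are the embeddings that are rational equivalences. It contains $\mathcal B$.

The projection to $\mathrm{Cob}$ restricts to a functor $\mathcal M\to\mathcal W$ extending $w$. To see this, note that $\partial_+N_i$ is simply connected because $N_i$ is thin. It is rationally acyclic by duality in $M\setminus N_i$. The complement $W$ of a morphism $N\to N'$ is simply connected by van Kampen's theorem. Finally, $H_*(W,\partial_+N)=H_*(N',N)$ is finite, and it vanishes in degrees at most two since $N$ and $N'$ are 2-connected.

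**Proposition 5.2.** *The functor $N\mapsto(E_N)_{\mathbb Q}$ induces an equivalence $|\mathcal M|\simeq\mathcal R$.*

*Proof.* Let $\mathcal L$ be the fiber of the functor $\mathcal M\to\mathcal R$. Since $\mathcal R$ is a connected groupoid, it suffices to show that $|\mathcal L|$ is contractible. The inclusions into $M$ lift the tower to a functor $\mathbb N^{\mathrm{op}}\to\mathcal L$. By Theorem 4.3, $\mathrm{colim}_i\mathrm{Map}_{\mathcal L}(N_i,y)$ is contractible for every object $y$. Quillen's Theorem A gives $|\mathcal L|\simeq|\mathbb N^{\mathrm{op}}|\simeq *$. ∎

**Proposition 5.3.** *For every standard generator $x$, the class $w^*x\in H^*(\mathcal B;\mathbb Q)$ extends to $\mathcal R_{\Lambda_{\mathbb Q}}\simeq\langle S\rangle_{h\Gamma_{\mathbb Q}}$.*

*Proof.* Identify each $(E_{N_i})_{\mathbb Q}$ with $(E_M)_{\mathbb Q}$ by the inclusion. Each morphism $e$ of $h\mathcal M$ then determines an element $r(e)\in\mathcal E(\mathbb Q)$.

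For an object $N$, let $\Lambda_N$ be the image of $\pi_0\mathrm{Diff}_\partial(N)$ in $\mathrm{Aut}_{h\mathcal M}(N)$. The restriction of $r$ to $\Lambda_N$ has finite kernel by Proposition 3.2. Its image has finite index in $\Lambda$, by Lemma 4.1 applied to $N\subset M$. The functor $h\mathcal M\to h\mathcal W$ sends all of $\Lambda_N$ to the identity.

Let $\widetilde{\mathcal M}$ be the ordinary category of pairs $(N,g)$ with $N\in\mathcal M$ and $g\in\mathcal E(\mathbb Q)$. A morphism $(N,g)\to(N',g')$ is a morphism $e$ of $h\mathcal M$ with $g'r(e)=g$. The group $\mathcal E(\mathbb Q)$ acts freely by left multiplication, with quotient $h\mathcal M$. The proof of Proposition 5.2, applied to sets of components, shows that $|\widetilde{\mathcal M}|$ is contractible.

Let $\mathcal G_n$ be the groupoid of chains of $n$ composable morphisms in $\widetilde{\mathcal M}$, with those isomorphisms of chains whose components lie in the groups $\Lambda_N$. Put $J_n=\pi_0\mathcal G_n$. The simplicial set $J$ has three properties.

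*(a) It is rationally acyclic.* The realization of $[n]\mapsto|\mathcal G_n|$ is equivalent to $|\widetilde{\mathcal M}|$, since in the other simplicial direction every level is the nerve of a category equivalent to $\widetilde{\mathcal M}$. The automorphism groups in $\mathcal G_n$ lie in products of the finite kernels of $r|_{\Lambda_N}$. So $|\mathcal G_n|\to J_n$ is a rational equivalence.

*(b) Its stabilizers in $\mathcal E(\mathbb Q)$ are commensurable with $\Lambda$.* Consider a chain starting at $(N,g)$. Its stabilizer is contained in that of its first vertex, which is $g\,r(\Lambda_N)g^{-1}$. Conversely, a diffeomorphism of $N$ relative to the boundary extends by the identity along the whole chain. So the stabilizer equals this group, which is arithmetic in $\mathcal E$.

*(c) The map of nerves induced by $\widetilde{\mathcal M}\to h\mathcal W$ factors through $J/\mathcal E(\mathbb Q)$.* This holds because the functor is invariant under $\mathcal E(\mathbb Q)$ and sends the groups $\Lambda_N$ to identities.

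By (a), (b) and Lemma 2.3, $J/\Lambda_{\mathbb Q}$ is rationally acyclic.

Let $\mathcal M'\to\mathcal M$ be the covering category associated to $\Lambda_{\mathbb Q}$. It contains $\mathcal B$, and $|\mathcal M'|\simeq\mathcal R_{\Lambda_{\mathbb Q}}$ by Proposition 5.2. It maps to $\widetilde{\mathcal M}/\Lambda_{\mathbb Q}$, carrying $\mathcal B$ to the subgroupoid $B\Lambda_M$. The nerve of this subgroupoid maps to a single vertex of $J/\Lambda_{\mathbb Q}$. By (c) we obtain a commutative square of pairs
$$\begin{array}{ccc}(|\mathcal M'|,\mathcal B)&\longrightarrow&(|\mathcal W|,B\mathcal D)\\ \downarrow&&\downarrow\\ (|J/\Lambda_{\mathbb Q}|,*)&\longrightarrow&(|h\mathcal W|,*).\end{array}$$
By Lemma 5.1, $\delta x$ comes from the lower right corner. The lower left corner has no rational cohomology. Hence $\delta(w^*x)=0$ in $H^*(|\mathcal M'|,\mathcal B;\mathbb Q)$, which is the claim. ∎

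**Theorem 5.4.** *There are a space $\mathcal Y$ over $B\Gamma_{\mathbb Q}$ and a map $B\mathrm{Diff}_\partial(M)\to\mathcal Y$ covering $B\Gamma\to B\Gamma_{\mathbb Q}$ which is a rational equivalence on fibers. In particular, Theorem D holds.*

*Proof.* The standard generators identify $(B\mathcal D)_{\mathbb Q}$ with a product of Eilenberg–Mac Lane spaces. By Proposition 5.3, the map $\mathcal B\to(B\mathcal D)_{\mathbb Q}$ therefore extends to $\langle S\rangle_{h\Gamma_{\mathbb Q}}$. Let $\mathcal Y$ be the fiber of such an extension. It receives a map from $B\mathrm{Diff}_\partial(M)$ by (3).

On the fibers over $B\Gamma$ and $B\Gamma_{\mathbb Q}$, this is a map of principal fibrations with connected groups $\mathcal D$ and $\mathcal D_{\mathbb Q}$. The map of bases is a rational equivalence by Proposition 3.3. Hence so is the map of total spaces.

For a subgroup $\Gamma'\subset\Gamma_{\mathbb Q}$ commensurable with $\Gamma$, let $\mathcal Y_{\Gamma'}$ be the associated covering. Each $g\in\Gamma_{\mathbb Q}$ gives two finite coverings $\mathcal Y_{\Gamma\cap g^{-1}\Gamma g}\to\mathcal Y_\Gamma$, lying over the usual Hecke correspondence of $B\Gamma$. Pullback and transfer along these define the Hecke action, on cohomology and on the Serre spectral sequence. ∎

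### 5.3 The model and its cohomology

**Theorem 5.5.** *Theorem A holds with the algebra $S$ of Proposition 3.3. Moreover, $\tau$ can be chosen with values in $\Omega^*(X)^{G_\infty^\circ}\otimes S^{G^\circ}$.*

*Proof.* By Proposition 3.3, $\mathcal B$ is rationally equivalent to $\langle S\rangle_{h\Gamma}$. The latter has the cdga model $\Omega^*(B\Gamma;S)$ of polynomial forms with local coefficients [BZ, Proposition 3.38]. The group $\Gamma$ acts properly on the contractible manifold $X$. So by de Rham's theorem, this model becomes $\Omega^*(X;S)^\Gamma$ over $\mathbb R$.

The fibration (3) is principal, and $H^*(B\mathcal D;\mathbb Q)$ is free of finite type. A model for $B\mathrm{Diff}_\partial(M)$ is thus obtained from any model for $\mathcal B$ by adjoining $\Pi$ freely. The differential sends a generator to any cocycle representing the corresponding class $w^*x$. It remains to choose these cocycles invariantly.

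Since $G$ is reductive, there is an equivariant choice of cocycle representatives $H^*(S)\to S$, and it is a quasi-isomorphism of complexes. It identifies the map $H^*(\Gamma_{\mathbb Q};S)\to H^*(\Gamma;S)$ with the sum over $t$ of the maps
$$H^*(\Gamma_{\mathbb Q};H^tS)\longrightarrow H^*(\Gamma;H^tS).$$
By Proposition 5.3, every component of $w^*x$ lies in the image. Proposition 2.5 provides the required invariant representatives.

The statement for finite-index subgroups follows by pulling back the construction. ∎

*Proof of Corollary B.* The standard identification [BW, Ch. VII, §2] gives
$$\Omega^*(X;S)^\Gamma\otimes\mathbb C=C^*\bigl(\mathfrak g,K;C^\infty(\Gamma\backslash G_\infty)\otimes S\bigr).$$
Under it, the $G_\infty$-invariant forms correspond to the constant functions. So $\tau$ takes values in the cocycles of the algebra $C^*(\mathfrak g,K;S)$, over which every $C^*(\mathfrak g,K;V\otimes S)$ is a dg module. Thus $\mathcal H_M^*$ is a well-defined functor, and
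$$H^*(B\mathrm{Diff}_\partial(M);\mathbb C)=\mathcal H_M^*\bigl(C^\infty(\Gamma\backslash G_\infty)\bigr).$$

Filter the defining complex by word length in $\Pi$ and by degree in $S$. These filtrations are finite in each total degree. So $\mathcal H_M^*$ inverts every map of modules that induces isomorphisms on $H^*(\mathfrak g,K;-\otimes E)$ for all algebraic representations $E$. This applies to the inclusions of the following submodules into the smooth functions:

- the automorphic forms, if $\Gamma$ is a congruence subgroup [Fra, Theorem 18];
- $\bigoplus_\pi\pi^{m(\pi)}$, if $\Gamma$ is cocompact [BW, Ch. VII];
- the functions of uniform moderate growth, for every $\Gamma$ [Bor, §3].

For disconnected groups, one applies these results to a normal subgroup of finite index and takes invariants. This proves (1) and the cocompact case of (2).

Cusp forms are rapidly decreasing. Integration against them therefore projects the $K$-finite functions of uniform moderate growth onto each summand $\pi^{m(\pi)}$, by a map of $(\mathfrak g,K)$-modules. These projections give the injectivity in (2).

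For (3), filter by the degree of forms on $X$, and let $\tau_s$ be the component of $\tau$ of form degree $s$. The algebra $(S\otimes\mathrm{Sym}(\Pi),d+\tau_0)$ models the fiber $B\mathrm{Diff}_\partial(M)_u$. Since $G^\circ$ is semisimple, there are no invariant 1-forms, so $\tau_1=0$. The spectral sequence computing $\mathcal H_M^*(\pi)$ thus has
$$E_2^{s,t}=H^s\bigl(\mathfrak g,K;\pi\otimes H^t(B\mathrm{Diff}_\partial(M)_u;\mathbb C)\bigr).$$
For $\pi$ in the discrete series this vanishes unless $s=q$ [BW, Ch. II, §5], so the spectral sequence collapses. The row $t=0$ consists of the classes pulled back from $B\Gamma$, which gives the last assertion. ∎

*Proof of Corollary C.* For a standard generator $x$, the restriction of $w^*x$ to the fiber over $B\Gamma$ lies in $H^*(S)^\Gamma=H^*(S^G)$. Represent it by a rational cocycle $c_x\in S^G$.

Over $B(\Gamma\cap G_\infty^\circ)$, Theorem 5.5 expresses $w^*x-[c_x]$ as a sum of products, each with a factor that is an invariant form of positive degree. By assumption, this difference vanishes over the finite covering of $B$. By transfer it vanishes over $B$, and it does so rationally because it is a rational class.

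Hence $f^*B\mathrm{Diff}_\partial(M)$ has the rational model $\Omega^*(B;S')$. Here $S'=S\otimes\mathrm{Sym}(\Pi)$, with the differential of the new generators given by the $c_x$. The algebra $S'$ models the fiber of (1), and it is a cdga in algebraic $G$-representations. As a complex of representations it is therefore split. For split coefficients, the cohomology of $\Omega^*(B;S')$ is isomorphic as an algebra to $H^*(B;H^*(S'))$, by [BS, §2] or the proof of [BZ, Theorem 3.41]. ∎
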